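\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathrsfs,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{block}[equation]{}
\numberwithin{equation}{section}

\newcommand{\XX}{\mathscr{X}}
\newcommand{\YY}{\mathscr{Y}}
\newcommand{\ZZ}{\mathscr{Z}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\NN}{\mathscr{A}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Gal}{\mathrm{Gal}}
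\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\length}{\mathrm{length}}

\begin{document}
\title{Reduction types of curves under deeply wild base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that after a sufficiently wild base change, the reduction type of any curve over a discretely valued field is computed by a twist, in characteristic $p$, of its semistable special fiber. There is no restriction on the genus, the Galois group or the ramification jumps. It follows that in a $\Z_p$-tower the reduction type is eventually periodic, apart from chains whose lengths obey an exact formula of Iwasawa type. We prove a similar formula for the N\'eron differentials of any abelian variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
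\tableofcontents

\section{Introduction}

\begin{block}[Aim]
When a curve becomes semistable over a tame extension, its regular model can be read off from the Galois action on the semistable fiber and the thicknesses of the nodes. For wild extensions this is false, and the regular model has been described only in special situations, such as those of \cite{L10,L14,OW,W}. We show that such a description exists for every curve and every Galois group once the base field is ramified deeply enough. The main result is Theorem \ref{thm: tilt}, and its main application is Theorem \ref{thm: tower}.
\end{block}

\begin{block}[Notation]\label{notation} The following conventions hold throughout.
\begin{enumerate}[label=(\roman*)]
\item $K$ is a complete discretely valued field with ring of integers $K^\circ$, uniformiser $\pi_K$ and normalised valuation $v_K$. Its residue field $\kappa$ is algebraically closed of characteristic $p>0$.
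\item For a finite Galois extension $L/K$, we let $d(L/K)$ be the $v_L$-valuation of the different, and we put $D(L/K)\coloneqq d(L/K)+1$. Thus $D(L/K)\ge[L:K]$.
\item Models of curves are proper, flat and normal. A model $\XX$ is \emph{snc} if it is regular and $\XX_{s,\red}$ has strict normal crossings. Its \emph{labelled graph} $\Gamma(\XX)$ has a vertex for each component, labelled by multiplicity and genus, and an edge for each intersection point. In positive genus it determines the labelled graph of the minimal snc model, which is the \emph{reduction type}.
\item $C$ is a smooth projective geometrically connected $K$-curve. We fix a finite Galois extension $L/K$ and a semistable $L^\circ$-model $\YY$ of $C_L$ to which the Galois action extends, for instance the stable model. Its special fiber is $Y$, and $\theta_\nu$ is the thickness of a node $\nu\in Y$. A \emph{branch} is a point of the normalisation $\widetilde Y$ above a node.
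\end{enumerate}
\end{block}

\begin{block}[Tilts and twists]\label{def: tilt}
Put $G=\Gal(L/K)$ and $D=D(L/K)$. A \emph{tilt} of $L/K$ is a Galois extension $L^\flat=\kappa((t))$ of $K^\flat=\kappa((s))$ with group $G$, together with a $G$-equivariant isomorphism
$$L^\circ/\pi_L^{21D}\cong\kappa[[t]]/t^{21D}$$
inducing the identity on $\kappa$. The associated \emph{twist} is the quotient by the diagonal action
$$C^\flat\coloneqq(\widetilde Y\times_\kappa\Spec L^\flat)/G.$$
This is a smooth projective $K^\flat$-curve, possibly disconnected. Each $G$-orbit of branches gives a closed point of $C^\flat$. The twist depends on $C$ only through the $G$-curve $Y$.

For a finite extension $K'/K$ put $L'=LK'$. The group $\Gal(L'/K')\subset\Gal(L/K)$ acts on $Y$, so the same definitions apply to $L'/K'$.
\end{block}

\begin{theorem}[Tilting reduction types]\label{thm: tilt}
Let $K'/K$ be a finite extension, and put $L'=LK'$ and $G=\Gal(L'/K')$. Assume that
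\begin{equation}\label{eq: deep}
[L':L]\ge 23\,D(L'/K').
\end{equation}
Then $L'/K'$ has a tilt. For any tilt there are an snc model $\XX^\flat$ of $C^\flat$ and, for each $G$-orbit of branches $b$, an integer $M_b$ and a vertex $x_b$ of $\Gamma(\XX^\flat)$ of multiplicity $m_b=[G:G_b]$. These data depend only on $L^\flat/K^\flat$ and the $G$-curve $Y$, and they have the following property.

For each $G$-orbit of nodes $\nu$, with branches $b$ and $b'$, put
$$\ell_\nu\coloneqq\frac{[L':L]\,\theta_\nu-M_b-M_{b'}}{|G_\nu|},$$
and add vertices of genus $0$ to $\Gamma(\XX^\flat)$ as follows.
\begin{enumerate}[label=(\roman*)]
\item If $G_\nu$ fixes the two branches, join $x_b$ to $x_{b'}$ by a chain of $\ell_\nu$ edges whose vertices have multiplicity $m_b$.
\item If $G_\nu$ exchanges them, attach to $x_b$ a chain of $\ell_\nu+2j_\nu$ edges whose vertices have multiplicity $m_b$, and attach to its end two leaves of multiplicity $m_b/2$. Here $j_\nu=d(L'^{\,G_b}/L'^{\,G_\nu})-1$.
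\end{enumerate}
The result is the labelled graph of an snc model of $C_{K'}$.
\end{theorem}

\begin{remark}
Condition \eqref{eq: deep} says that $[L':L]$ is large and that the different of $L'/K'$ is small when measured with $v_L$. It therefore holds for all large finite subextensions $K'$ of an infinite deeply ramified extension of $K$ \cite{CG}, \cite[\S6.6]{GR}. Examples are $\Z_p$-extensions and the tower $K(\pi_K^{1/p^n})$. The condition does not force $C_{K'}$ to be semistable or tame: the group $G$ can be all of $\Gal(L/K)$.

If $C$ has potentially good reduction and $\YY$ is smooth, the theorem says that $C_{K'}$ and $C^\flat$ have the same reduction type. The wild quotient singularities that occur are then those of a product of two curves in characteristic $p$. For $G=\Z/p\Z$ these were resolved in \cite{L18,Mit}.
\end{remark}

\begin{example}\label{example}
Let $C$ be an elliptic curve, and suppose that $|G|=2$ and that $C_{K'}$ has additive reduction. Put $j=d(L'/K')-1$ and assume \eqref{eq: deep}.

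First let $C$ be potentially multiplicative, with $j$-invariant of valuation $-n$ over $K'$. Take for $Y$ two lines which are exchanged by $G$ and meet in two fixed nodes. The thicknesses over $L'$ add up to $2n$. Case (ii) applies to both nodes and gives the type $I^*_{n+4j}$, in agreement with \cite[2.8]{L10}.

Next let $p=2$ and let $C$ be potentially supersingular. Then $C^\flat$ is $y^2+y=x^3+f$, where $f\in K^\flat$ has odd valuation $-j$. By Tate's algorithm the type is $II^*$, $I_0^*$ or $II$ according as $j\equiv1,3,5\pmod 6$. Without \eqref{eq: deep} the types $I_m^*$ with $m>0$ also occur \cite{Wang}, so some such hypothesis is needed.
\end{example}

\begin{block}[Application: towers]
In the next two theorems $\kappa=\overline{\F}_p$, and $K=K_0\subset K_1\subset\cdots$ are the layers of a $\Z_p$-extension. A function of $n$ is called \emph{periodic} if it depends only on $n$ modulo some positive integer.
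\end{block}

\begin{theorem}[Reduction types in $\Z_p$-towers]\label{thm: tower}
Suppose that $g(C)\ge2$ and that $\YY$ is the stable model. For $n\gg0$, the curve $C_{K_n}$ has an snc model whose labelled graph is periodic in $n$, except for the lengths of finitely many chains. Each of these lengths is a constant multiple of $p^n$ plus a periodic function. In particular, for $n\gg0$:
\begin{enumerate}[label=(\roman*)]
\item if $C$ has potentially good reduction, the reduction type of $C_{K_n}$ is periodic;
\item the special fiber of the minimal regular model of $C_{K_n}$ has $\mu p^n+\varepsilon(n)$ components, where $\mu=\sum_{\nu\in Y}\theta_\nu/[L:K]$ and $\varepsilon$ is periodic;
\item the order of the N\'eron component group of the Jacobian of $C_{K_n}$ is a polynomial in $p^n$ with periodic coefficients.
\end{enumerate}
\end{theorem}

\begin{block}[Abelian varieties]
Let $A$ be an abelian variety over $K$, and write $\NN_F$ for the N\'eron model of $A_F$. If $A_L$ is semistable, Chai's base change conductor \cite{Chai} is
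$$c(A)=\frac1{[L:K]}\,\length_{L^\circ}\big(\Lie\,\NN_L\,/\,(\Lie\,\NN_K\otimes L^\circ)\big).$$
\end{block}

\begin{theorem}[N\'eron differentials in $\Z_p$-towers]\label{thm: abelian}
For every abelian variety $A/K$ there is a periodic function $\varepsilon$ such that for $n\gg0$
$$\length_{K_n^\circ}\big(\Lie\,\NN_{K_n}\,/\,(\Lie\,\NN_K\otimes K_n^\circ)\big)=c(A)\,p^n-\varepsilon(n).$$
\end{theorem}

Our last result is a converse to Theorem \ref{thm: tilt}. Every twist of a stable curve occurs in mixed characteristic, whether or not the action of $G$ on $Y$ lifts to characteristic zero.

\begin{theorem}[Untilting]\label{thm: lift}
Let $Y/\kappa$ be a stable curve of genus at least $2$ with an action of a finite group $G$. Let $L^\flat/K^\flat$ be a $G$-extension of Laurent series fields over $\kappa$. Suppose that $K$ has characteristic $0$ and $|G|\,v_K(p)\ge22\,D(L^\flat/K^\flat)$.

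Then $L^\flat/K^\flat$ is a tilt of a $G$-extension $L/K$, and there is a smooth curve $C/K$ whose stable model over $L^\circ$ has special fiber $Y$, with the given action as Galois action. The conclusion of Theorem \ref{thm: tilt} holds for this curve with $K'=K$.
\end{theorem}

\begin{block}[The method]
The base change of $\YY$ to $L'^\circ$ is constant modulo $\pi_L$, which is a high power of $\pi_{L'}$. We carry a resolution of the constant family across this congruence. The main point is to bound the precision this costs in terms of the different alone, and for that we use the different function of \cite{W}. The nodes become too thick for the congruence to see, and we treat them by a separate descent argument.
\end{block}

\begin{block}[Related work]
For tame base change see \cite{Vie,Hal,HN}. In the wild case, Lorenzini \cite{L10,L14} and Obus--Wewers \cite{OW} treat potentially multiplicative elliptic curves and weakly wild singularities. Waeterschoot \cite{W} computes the Euler characteristic of the resolution graph in the $p$-cyclic case. T.~and V.~Dokchitser \cite{DD} control local invariants of elliptic curves in towers up to bounded error. In the terminology of \cite{Dok}, the graphs in Theorem \ref{thm: tower} run periodically through finitely many families.

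The idea that a model is determined by a truncation of its Galois descent datum is due to Chai--Yu \cite{CY} and Chai \cite{Chai} for N\'eron models. Liu--Lu \cite{LL} developed it for elliptic curves, and Schrettner \cite{Sch} proves local constancy of reduction types over a fixed field. The comparison of truncated extensions goes back to Krasner and Deligne \cite{Del}, and for towers to Fontaine and Wintenberger \cite{Win}. We borrow the word ``tilt'' from Scholze. The dimension count in Section \ref{sec: towers} follows an idea of \cite[\S2]{LLR}.
\end{block}

\begin{remark}[Outlook]
We do not determine the reduction type below the threshold \eqref{eq: deep}. By Example \ref{example}, it then depends on more than the special fiber. We also do not follow the action of Frobenius, so Theorem \ref{thm: tower}(iii) concerns geometric component groups and not Tamagawa numbers. The constants $21$, $22$ and $23$ have not been optimised.
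\end{remark}

\begin{block}[Overview]
Section \ref{sec: prelim} contains estimates for semilinear actions and the construction of tilts. Section \ref{sec: twist} constructs $\XX^\flat$ and bounds its depth. Section \ref{sec: nodes} treats thick nodes. Theorem \ref{thm: tilt} is proved in Section \ref{sec: proof}, Theorems \ref{thm: tower} and \ref{thm: abelian} in Section \ref{sec: towers}, and Theorem \ref{thm: lift} in Section \ref{sec: lift}.
\end{block}

\section{Preliminaries on semilinear actions}\label{sec: prelim}

\begin{block}[Notation for Sections \ref{sec: prelim}--\ref{sec: proof}]\label{trace}
Let $L/K$ be Galois with group $G$ of order $e$. Write $\pi=\pi_L$, $v=v_L$, $d=d(L/K)$ and $D=d+1$. Let $\varpi\in K^\circ$ generate $\mathrm{Tr}_{L/K}(L^\circ)$. Then $v(\varpi)=e\lfloor d/e\rfloor<D$ by \cite[III.3]{Serre}.

For a subgroup $H\subset G$, summing over coset representatives gives an element $\lambda\in L^\circ$ with $\sum_{h\in H}h(\lambda)=\varpi$. If $(c_h)$ is a $1$-cocycle of $H$ in an $L^\circ$-module with semilinear action, then
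\begin{equation}\label{eq: average}
\varpi c_\sigma=z-\sigma z,\qquad\text{where } z=\sum_{h\in H}h(\lambda)c_h.
\end{equation}
\end{block}

\begin{lemma}\label{lem: semilinear}
Let $H\subset G$ be a subgroup.
\begin{enumerate}[label=(\alph*)]
\item Let $M$ be a flat $L^\circ$-module with semilinear $H$-action, and let $n\ge v(\varpi\pi_K^i)$. Then $M^H/\pi_K^iM^H$ is the image of $(M/\pi^nM)^H$ in $M/\pi_K^iM$.
\item Let $B$ be a flat local $L^\circ$-algebra with $\pi\in\mm_B$ and semilinear $H$-action. Let $(U_\sigma)$ be a cocycle with values in $1+\pi^aB$, where $a\ge D$. Then $U_\sigma=\beta/\sigma\beta$ for a unit $\beta\in1+\pi^a\varpi^{-1}B$.
\item Let $H$ act on $\mm_L^r$ by maps $z\mapsto\Phi_\sigma(\sigma z)$, where the $\Phi_\sigma$ are tuples of power series over $L^\circ$. If $z_0$ is fixed modulo $\pi^a$ and $a>2v(\varpi)$, then there is a fixed point congruent to $z_0$ modulo $\pi^a\varpi^{-1}$.
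\end{enumerate}
\end{lemma}

\begin{proof}
Part (a): by flatness, $M^H/\pi_K^iM^H$ embeds in $M/\pi_K^iM$. Suppose that $\sigma m-m=\varpi\pi_K^ic_\sigma$ for all $\sigma$. Then $(c_\sigma)$ is a cocycle, and with $z$ as in \eqref{eq: average} the element $m+\pi_K^iz$ is invariant.

Part (b): take $\beta=\varpi^{-1}\sum_hh(\lambda)U_h$.

Part (c): translate so that $z_0=0$, and write $\Phi_\sigma(z)=c_\sigma+A_\sigma z+O(z^2)$ with $c_\sigma\equiv0\bmod\pi^a$. The maps $z\mapsto A_\sigma\sigma(z)$ define a semilinear action on $(\pi^aL^\circ/\pi^{2a}L^\circ)^r$, for which $(c_\sigma)$ is a cocycle. By \eqref{eq: average}, the point $z_1=\varpi^{-1}\sum_hh(\lambda)c_h$ is fixed modulo $\pi^{2a}\varpi^{-2}$. It is divisible by $\pi^a\varpi^{-1}$. Since $2a-2v(\varpi)>a$, iterating gives a sequence converging to the required fixed point.
\end{proof}

\begin{lemma}[Existence of tilts]\label{lem: tilt}
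If $p\in\pi^{23D}L^\circ$, then $L/K$ has a tilt.
\end{lemma}

\begin{proof}
Identify $L^\circ/\pi^{23D}$ with $\kappa[t]/t^{23D}$ by $\pi\mapsto t$. Let $s\in\kappa[[t]]$ lift the image of $\pi_K$, so that $K^\circ$ and $\kappa[[s]]$ have the same image. Let $f$ be the minimal polynomial of $\pi$ over $K$, and $f^\flat$ that of $t$ over $\kappa((s))$.

Lift $f$ to a monic polynomial $\tilde f$ over $\kappa[[s]]$. Then $\tilde f-f^\flat$ has degree less than $e$, and its value at $t$ is divisible by $t^{23D}$. The terms of this value have distinct valuations, so $f\equiv f^\flat$ modulo $t^{22D}$.

For $\sigma\in G$, let $t_\sigma$ lift $\sigma\pi$. Then $f^\flat(t_\sigma)$ is divisible by $t^{22D}$, and $(f^\flat)'(t_\sigma)$ has valuation $d$. By Hensel's lemma, $f^\flat$ has a root congruent to $t_\sigma$ modulo $t^{21D}$. These $e$ roots are distinct modulo $t^D$, because $d=\sum_{\sigma\ne1}v(\sigma\pi-\pi)$. So they define an action of $G$ on $\kappa((t))$ with fixed field $\kappa((s))$, and this is a tilt.
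\end{proof}

An extension and its tilt have the same numbers $v(\sigma\pi-\pi)$. Hence they have the same ramification filtration, and corresponding subextensions have the same different exponent.

\section{A model of the twist}\label{sec: twist}

\begin{block}[Vertex sets and formal fibers]\label{vertex sets}
We identify a component of a model with its divisorial point on the Berkovich curve. By contraction \cite[6.7/4]{BLR}, any finite set of divisorial points meeting each connected component is the vertex set of a unique model. The completed local ring of a model at a closed point is the ring of functions bounded by $1$ on the formal fiber \cite[7.4.1]{dJ}.
\end{block}

\begin{block}[The integers $M_b$]\label{Mb}
Fix a tilt $L^\flat/K^\flat$. Let $b$ be a branch, let $x$ be a local coordinate of $\widetilde Y$ at $b$, and let $\chi_b\colon G_b\to\kappa^\times$ be the character $\sigma\mapsto(\sigma x/x)(b)$. We also regard $\chi_b$ as taking values in the roots of unity of $K$.

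By Hilbert 90 there is $w\in L^\times$ with $\sigma w=\chi_b(\sigma)w$ for all $\sigma\in G_b$. The valuations of such elements form a class modulo $|G_b|$. This class consists of the integers $M$ which are divisible by the $p$-part of $|G_b|$ and satisfy $(\sigma\pi/\pi)^M\equiv\chi_b(\sigma)\bmod\pi$. It is therefore the same for $L$ and for $L^\flat$. Let $M_b$ be its least member with $M_b\ge4D$. Then $M_b<5D$, and $M_b$ depends only on the orbit of $b$.

Put $\YY^\flat=\widetilde Y\times_\kappa\Spec\kappa[[t]]$. In its formal fiber at $b$, let $\Delta_b$ be the open disc $v(x)>M_b$, with boundary point $x_b'$. Let $x_b$ be the image of $x_b'$ in $C^\flat$.
\end{block}

\begin{block}[Discrepancies and the different function]
Put $\ZZ=\YY^\flat/G$. This is a $\mathbb{Q}$-factorial model of $C^\flat$, and each of its connected components has irreducible special fiber. Let $x'$ be a divisorial point of $C^\flat_{L^\flat}$ with image $x$, and let $E'$ and $E$ be the corresponding divisors. Define
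$$A(x')=\frac{\text{log discrepancy of $E'$ for }(\YY^\flat,\YY^\flat_s)}{\ord_{E'}(t)},\qquad
a(x)=\frac{\text{log discrepancy of $E$ for }(\ZZ,\ZZ_{s,\red})}{\ord_E(s)}.$$
For example, $A(x_b')=M_b$.

As in \cite{W}, let $\delta(x')$ be the logarithmic different of $\OO_{E'}/\OO_E$ divided by $\ord_{E'}(s)$. The logarithmic different is the different exponent plus one, minus the ramification index. It is nonnegative and at most the different exponent. The field extension is generated by $t$, so the different divides $(f^\flat)'(t)$. Hence $0\le\delta\le d/e$.

Let $x_0'$ be the vertex of $\YY^\flat$ on the same connected component as $x'$. The map $\YY^\flat\to\ZZ$ is \'etale on the generic fiber. On this connected component its logarithmic ramification divisor is therefore $\delta(x_0')\,\mathrm{div}(s)$. Comparing this with the Riemann--Hurwitz formula at $E'$ gives $A(x')/e=a(x)+\delta(x')-\delta(x_0')$. Thus
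\begin{equation}\label{eq: compare}
|A(x')-e\,a(x)|\le d.
\end{equation}
\end{block}

\begin{lemma}\label{lem: blowups}
Let $\XX$ be a regular model dominating $\ZZ$, and suppose that $a\le a_0$ on its vertices.
\begin{enumerate}[label=(\alph*)]
\item Blowing up a singular point of $\XX_{s,\red}$ creates a vertex with $a\le a_0$.
\item Suppose that $\XX$ is snc, and blow up the centre of a divisorial point $x$ repeatedly until $x$ is a vertex. Then all new vertices have $a\le\max(a_0,a(x)+1)$.
\end{enumerate}
The same holds for $A$ and models dominating $\YY^\flat$.
\end{lemma}

\begin{proof}
Let the components $E_i$ through the centre have multiplicity $m_i$ in $\XX_s$ and multiplicity $\mu_i$ at the centre. The new vertex has
$$a=\frac{\sum\mu_im_i\,a(E_i)+2-\sum\mu_i}{\sum\mu_im_i}.$$
This proves (a). For (b) it remains to consider a centre lying on a single component $E_1$. The new vertex then has $a\le a(E_1)+1$. Moreover $a(E_1)\le a(x)$, because an snc pair is log canonical.
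\end{proof}

\begin{proposition}[The model $\XX^\flat$]\label{prop: model}
The twist $C^\flat$ has an snc model $\XX^\flat$ dominating $\ZZ$ such that:
\begin{enumerate}[label=(\roman*)]
\item each $x_b$ is a vertex, of multiplicity $[G:G_b]$, and the image of $\Delta_b$ is a formal fiber;
\item every point $x'$ above a vertex satisfies $A(x')\le8D-3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the minimal desingularisation of $\ZZ$ \cite{Lip}. Its canonical divisor plus the strict transform of $\ZZ_{s,\red}$ is nef over $\ZZ$. By the negativity lemma its components have log discrepancy at most $1$, so $a\le1$ on its vertices. Blow up singular points of the reduced fiber until the model is snc, and then extract the points $x_b$.

By \eqref{eq: compare} we have $a(x_b)\le(5D-1+d)/e$. By Lemma \ref{lem: blowups}, all vertices now satisfy $a\le1+(5D-1+d)/e$. A second use of \eqref{eq: compare} gives $A\le e+5D-1+2d\le8D-3$ above them.

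Finally, contract all vertices lying in the images of the discs $\Delta_b$. We check that the model is still snc at the resulting points. Choose $w\in L^\flat$ as in \ref{Mb} with valuation $M_b$, and put $u=x/w$. The ring of $\Delta_b$ is $\kappa[[t,u]]$, and $\sigma u/u\equiv1\bmod t^{4D}$ for $\sigma\in G_b$. By Lemma \ref{lem: semilinear}(b), some unit multiple $u_1$ of $u$ is invariant. The ring of invariants is therefore $F^\circ[[u_1]]$ with $F=(L^\flat)^{G_b}$. It is regular, and its special fiber is a smooth branch with multiplicity $[F:K^\flat]=[G:G_b]$.
\end{proof}

\section{Quotients of thick nodes}\label{sec: nodes}

\begin{definition}
Let $\YY$ be an $L^\circ$-scheme with semilinear $G$-action and special fiber $Y$. We say that $\YY$ is \emph{constant modulo $\pi^N$} if $p\in\pi^NL^\circ$ and there is a $G$-equivariant isomorphism of $L^\circ/\pi^N$-schemes
$$\YY\otimes L^\circ/\pi^N\cong Y\otimes_\kappa L^\circ/\pi^N.$$
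Here $G$ acts diagonally on the right, and $\kappa$ is embedded by Teichm\"uller representatives.
\end{definition}

\begin{block}[The inner annulus]\label{inner}
In this section the semistable model $\YY$ is constant modulo $\pi^N$, with $N=21D$. Let $\nu$ be a node with branches $b,b'$. Its completed local ring has a presentation
$$B=L^\circ[[x,y]]/(xy-q),\qquad v(q)=\theta_\nu\ge N,$$
in which $x$ and $y$ reduce modulo $\pi^N$ to coordinates of $Y$ along $b$ and $b'$. Indeed, arbitrary lifts have product divisible by $\pi^N$, and successive approximation makes the product constant without changing them modulo $\pi^N$.

Choose $w,w'\in L$ as in \ref{Mb}, with valuations $M_b$ and $M_{b'}$. The \emph{inner annulus} of $\nu$ is the locus where $v(x)>M_b$ and $v(y)>M_{b'}$. It is stable under $G_\nu$, and its ring is
$$B_1=L^\circ[[u,u']]/(uu'-q/ww'),\qquad u=x/w,\quad u'=y/w'.$$
Put $\ell=(\theta_\nu-M_b-M_{b'})/|G_\nu|$.
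\end{block}

\begin{proposition}\label{prop: node}
The singularity $\Spec B_1^{G_\nu}$ has an snc resolution whose graph is the one described in Theorem \ref{thm: tilt}(i) or (ii), with $\ell_\nu=\ell$. The vertices $x_b$ and $x_{b'}$ stand for the branches of the strict transform of the special fiber.
\end{proposition}

\begin{proof}
Put $H=G_b$ and $F=L^H$.

\emph{Step 1: descent to $F$.} Let $\sigma\in H$. The elements $x$ and $\sigma x$ have the same divisor on the normal scheme $\Spec B$, so $\sigma x=U_\sigma x$ for a unit $U_\sigma$. Modulo $\pi^N$ we have $\sigma x=a_\sigma(x)x$, where $a_\sigma\in\kappa[[x]]$ has constant term $\chi_b(\sigma)$. The annihilator of $x$ in $B/\pi^N$ is $(y)$. Hence $U_\sigma\equiv\chi_b(\sigma)$ modulo $(x,y,\pi^N)$.

Since $x,y\in\pi^{4D}B_1$, we get $\sigma u/u\in1+\pi^{4D}B_1$. The same holds for $u'$, and hence for $q/ww'$. By Lemma \ref{lem: semilinear}(b) there are an $H$-invariant element $u_1\in u(1+\pi^{3D}B_1)$ and an element $q_1\in F$ with the same valuation as $q/ww'$. With $u_1'=q_1/u_1$ we obtain
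$$B_1^H=F^\circ[[u_1,u_1']]/(u_1u_1'-q_1).$$
If $G_\nu=H$, then $v_F(q_1)=\ell$. The resolution is a chain of $\ell-1$ lines of multiplicity $[F:K]=m_b$, which is case (i).

\emph{Step 2: normalising the involution.} Now let $\tau\in G_\nu\setminus H$ and $F_0=L^{G_\nu}$. As in Step 1, $\tau x=Vy$ for a unit $V$ which is constant modulo $(x,y,\pi^N)$. So the $G_\nu$-invariant element $u_1\tau(u_1)$ lies in $q'(1+\pi^{3D}B_1)$ for some $q'\in L^\times$.

Apply Lemma \ref{lem: semilinear}(b) to the cocycle $\sigma q'/q'$ of $G_\nu$. This gives $q_0\in F_0$ such that
$$\eta\coloneqq u_1\tau(u_1)/q_0\in1+\pi^{2D}B_1.$$
The element $(\eta-1)/\varpi^2$ lies in the maximal ideal of $B_1^{G_\nu}$. By \ref{trace} there is $\lambda\in F^\circ$ with $\lambda+\tau\lambda=\varpi$. Hensel's lemma provides $\gamma$ in that maximal ideal with
$$\gamma+\lambda\tau(\lambda)\gamma^2=(\eta-1)/\varpi^2.$$
Then $\beta=1+\varpi\lambda\gamma$ satisfies $\beta\tau(\beta)=\eta$. So $u_2=u_1/\beta$ is a coordinate on the $F$-annulus with $\tau(u_2)=q_0/u_2$, and $v_F(q_0)=2\ell$.

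\emph{Step 3: embedding in the line.} Since $\kappa$ is algebraically closed, the norm $F^\times\to F_0^\times$ is surjective. Write $q_0=r\tau(r)$. Let $\alpha$ be a uniformiser of $F$, with minimal polynomial $h$ over $F_0$, so that $v_F(\alpha-\tau\alpha)=j_\nu+1$. Define $z$ by
$$\frac{u_2}r=\frac{z-\alpha}{z-\tau\alpha}.$$
Then $\tau z=z$. The annulus is the complement in the $z$-line of the closed disc $v_F(z-\alpha)\ge\ell+j_\nu+1$ and its conjugate. Its quotient by $\tau$ is thus an open subset of $(\PP^1_{F_0})^{\mathrm{an}}$ with a single boundary point $\xi$. This point lies on the path from the Gauss point to the closed point $h=0$, and it is characterised on that path by $v_F(h)=\ell+2j_\nu+2$.

Blow up the origin in the special fiber of $\PP^1_{F_0^\circ}$, and then the resulting node. We get a line $E_0$ of multiplicity $2$ meeting two lines of multiplicity $1$. The closure of $h=0$ meets $E_0$ transversally, and $\ord_{E_0}(h)=2$. Blowing up its closed point repeatedly gives a chain $E_1,E_2,\dots$ of lines of multiplicity $2$, with $\ord_{E_i}(h)=i+2$. Hence $\xi=E_{\ell+2j_\nu}$.

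By \ref{vertex sets}, $B_1^{G_\nu}$ is the completed local ring obtained by contracting all components that precede $\xi$. Multiplicities over $K$ are $[F_0:K]=m_b/2$ times those over $F_0$. This is case (ii).
\end{proof}

\section{Tilting reduction types}\label{sec: proof}

\begin{lemma}[Blowing up truncated surfaces]\label{lem: truncated}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $T$ be an effective divisor on a regular surface. Let $\rho$ be the blow-up of a closed point $z\in T$, with exceptional curve $E$. Then the scheme $\rho^*T-E$ depends functorially on the pair $(T,z)$.
\item Let $z$ be a closed point of an $L^\circ$-surface with completed local ring $L^\circ[[x,y]]/(xy-q)$, where $q\in\pi^2L^\circ$ may be zero. Then the blow-up of $z$, taken modulo $\pi^n$, depends functorially on the surface modulo $\pi^{n+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Rees algebra of the maximal ideal of a regular local ring is its symmetric algebra. So in (a), $\rho^*T-E$ is the Proj of the symmetric algebra of the ideal of $z$ in $T$.

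In (b) the local ring is a hypersurface of multiplicity $2$. The Rees algebra of its maximal ideal $\mm$ is therefore the quotient of $\Sym(\mm)$ by relations of degree $2$. Modulo $\pi^n$ it is determined by the modules $\mm^i/\pi^n\mm^i$ for $i\le2$ and their multiplication. These are subquotients of the local ring modulo $\pi^{n+2}$.
\end{proof}

\begin{proposition}\label{prop: main}
Suppose that $L^\flat/K^\flat$ is a tilt of $L/K$ and that $\YY$ is constant modulo $\pi^{21D}$. Then the conclusion of Theorem \ref{thm: tilt} holds with $K'=K$, for the data of \ref{Mb} and Proposition \ref{prop: model}.
\end{proposition}

\begin{proof}
By hypothesis, $\YY$ and $Y\times\Spec\kappa[[t]]$ are $G$-equivariantly isomorphic modulo $\pi^{21D}$. Here and below, truncations of the two base rings are identified by the tilt.

\emph{Step 1: removing the nodes.} On both surfaces, blow up the nodes of the special fiber, then the new non-regular closed points, and so on, $5D$ times in all. Each step adds a line on each side of each node and replaces $q$ by $q/\pi^2$. Call the blow-up of $\YY$ so obtained $\overline{\UU}$, and let $\UU$ be its regular locus.

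On the other side, normalising gives the surface obtained from $\YY^\flat$ by blowing up $5D$ times along each section $\{b\}\times\Spec\kappa[[t]]$. Let $\UU^\flat$ be the complement of the closed points of these sections. By Lemma \ref{lem: truncated}(b), $\UU$ and $\UU^\flat$ are equivariantly isomorphic modulo $\pi^{11D}$.

\emph{Step 2: transporting the vertices.} Let $V^\flat$ be the set of points above the vertices of $\XX^\flat$. None lies in a disc $\Delta_b$, so all have their centre on $\UU^\flat$. Let $\WW^\flat\to\UU^\flat$ be the equivariant sequence of point blow-ups which extracts them.

By Proposition \ref{prop: model} and Lemma \ref{lem: blowups}(b), every component of $\WW^\flat_s$ has $A\le8D-2$. A component of multiplicity $m$ has coefficient $m(A+1)-1$ in $K_{\WW^\flat/\YY^\flat}$. Hence
$$K_{\WW^\flat/\UU^\flat}\le K_{\WW^\flat/\YY^\flat}\le8D\cdot\WW^\flat_s.$$
Apply Lemma \ref{lem: truncated}(a) repeatedly, starting from $T=11D\cdot\UU^\flat_s$. At each stage the divisor is $11D$ times the special fiber minus the relative canonical divisor, so it is at least $3D$ times the special fiber. We obtain an equivariant sequence of point blow-ups $\WW\to\UU$ and an equivariant isomorphism
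\begin{equation}\label{eq: W}
\WW\otimes L^\circ/\pi^{3D}\cong\WW^\flat\otimes\kappa[[t]]/t^{3D}.
\end{equation}

Let $V$ be the set of components of $\WW_s$ corresponding to $V^\flat$. Let $\XX_L$ and $\XX_L^\flat$ be the models with vertex sets $V$ and $V^\flat$. Then $\XX^\flat=\XX_L^\flat/G$, and we put $\XX=\XX_L/G$.

\emph{Step 3: comparing local rings.} The model $\XX_L$ dominates $\YY$. It is a contraction of the proper model $\overline{\WW}$ obtained by performing the same blow-ups on $\overline{\UU}$. The inner annuli of \ref{inner} are formal fibers of $\XX_L$. Let $z$ be any other closed point of $\XX_L$. Its fiber $E_z$ in $\overline{\WW}$ is contained in $\WW$. Through \eqref{eq: W}, these points $z$ correspond bijectively to the closed points $z^\flat$ of $\XX^\flat_L$ whose formal fiber is not a disc $\Delta_b$.

The singularities of $\YY$ are rational, and $E_z$ is contracted in $\YY$. So the formal completion $\widehat{\WW}_z$ along $E_z$ has $H^1(\OO)=0$. For the completed local ring $B_z$ of $\XX_L$, the theorem on formal functions then gives
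$$B_z/\pi^{3D}=H^0(\widehat{\WW}_z,\OO/\pi^{3D}).$$
The same holds at $z^\flat$. Hence $B_z/\pi^{3D}\cong B_{z^\flat}/t^{3D}$, equivariantly for the stabiliser $G_z$.

The completed local rings of $\XX$ and $\XX^\flat$ below these points are $R=B_z^{G_z}$ and $R^\flat=B_{z^\flat}^{G_z}$. Since $v(\varpi\pi_K^2)<3D$, Lemma \ref{lem: semilinear}(a) gives compatible isomorphisms
$$R/\pi_K^2\cong R^\flat/s^2,\qquad R/\pi_K\cong R^\flat/s.$$
By the first, $R$ has embedding dimension $2$, so it is regular. By the second, its special fiber has normal crossings support, with the same multiplicities as that of $R^\flat$.

Lemma \ref{lem: semilinear}(a) applies equally to the completed local rings at the points of $V$. It shows that corresponding components of $\XX$ and $\XX^\flat$ have the same function field and multiplicity. All these identifications come from \eqref{eq: W}, so they respect incidence.

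\emph{Step 4: inserting the chains.} The remaining closed points of $\XX$ are indexed by the orbits of nodes, and their completed local rings are the rings $B_1^{G_\nu}$. Resolving them by Proposition \ref{prop: node} gives an snc model of $C$ with the required graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: tilt}]
Put $D=D(L'/K')$. We have $v_{L'}(\pi_L)=[L':L]\ge23D$, and $\pi_L$ divides $p$. So $L'/K'$ has a tilt by Lemma \ref{lem: tilt}.

The model $\YY'=\YY\otimes_{L^\circ}L'^\circ$ is semistable, with thicknesses $[L':L]\theta_\nu$. It carries the diagonal action of $G$, and there is an equivariant identification
$$\YY'\otimes L'^\circ/\pi_L=Y\otimes_\kappa L'^\circ/\pi_L.$$
Thus $\YY'$ is constant modulo $\pi_{L'}^{21D}$. Now apply Proposition \ref{prop: main} to $C_{K'}$.
\end{proof}

\section{Curves and abelian varieties in towers}\label{sec: towers}

\begin{block}[Reminder on fields of norms]\label{norms}
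Let $K_\infty=\bigcup K_n$ be a $\Z_p$-extension and put $L_n=LK_n$. For $n$ large, $G=\Gal(L_n/K_n)$ does not depend on $n$, and $[L_{n+1}:L_n]=p$. The towers are arithmetically profinite, and we use the following results of \cite[\S\S2.2, 2.3, 3.1]{Win}.
\begin{enumerate}[label=(\roman*)]
\item The field of norms of $\bigcup L_n$ is a field $\kappa((t))$. It is Galois with group $G$ over the field of norms of $K_\infty$.
\item There are $G$-equivariant ring isomorphisms $\phi_n\colon\kappa[[t]]/t^{r_n}\to L_n^\circ/\pi_{L_n}^{r_n}$, with $r_n\to\infty$.
\item For a suitable identification of the residue field, $\phi_n$ induces $a\mapsto a^{p^{-n}}$ on $\kappa$.
\end{enumerate}
By (ii), the number $D=D(L_n/K_n)$ is constant for $n\gg0$. Since $[L_n:L]\to\infty$, condition \eqref{eq: deep} holds for $n\gg0$. By (iii), a tilt of $L_n/K_n$ is given by the fixed field $\kappa((t))$, with its $\kappa$-algebra structure twisted by the $n$-th power of Frobenius.
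\end{block}

\begin{proof}[Proof of Theorem \ref{thm: tower}]
By \ref{norms}, the twist at level $n$ is the twist of $Y^{(p^n)}$ by the fixed $G$-extension $\kappa((t))$. The curve $Y$, its branches and the action of $G$ are defined over a finite field $\F_{p^f}$. So $\Gamma(\XX^\flat)$, the vertices $x_b$ and the integers $M_b$ and $j_\nu$ can be taken to depend only on $n$ modulo $f$. Since $[L_n:L]=p^n|G|/[L:K]$, we have
$$\ell_\nu=\frac{[G:G_\nu]\,\theta_\nu}{[L:K]}\,p^n-\frac{M_b+M_{b'}}{|G_\nu|}.$$
Theorem \ref{thm: tilt} now gives the main assertion and (i).

For (ii), the leading coefficients of the $\ell_\nu$ add up to $\mu$. It suffices to show that no $x_b$ and no added vertex is contracted on the way to the minimal regular model. The number of contracted curves then depends only on $\Gamma(\XX^\flat)$ with its marked vertices.

The added vertices have self-intersection $-2$, so the first of these curves to be contracted would be some $x_b$. At that moment it has self-intersection $-1$ and an added neighbour of the same multiplicity. It therefore meets nothing else. Let $C_1$ be the connected component of $C^\flat$ containing $x_b$. All its other vertices have then been contracted onto $x_b$. It follows that
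$$\sum_{x}m(x)\big(2-2g(x)-\mathrm{val}(x)\big)=m_b>0,$$
where $x$ runs over the vertices on $C_1$ and valencies are taken in the enlarged graph. By adjunction, this sum is the Euler characteristic of the geometric curve $C_1$ with its branch points $b$ removed. That is negative because $Y$ is stable, a contradiction.

For (iii), the component group is the torsion subgroup of the cokernel of the intersection matrix \cite[9.6/1]{BLR}. By the matrix-tree theorem its order is
$$\gcd_x(m(x))^2\ \prod_xm(x)^{\mathrm{val}(x)-2}\ \sum_T\ \prod_{[x,y]\notin T}\frac1{m(x)m(y)},$$
where $T$ runs over the spanning trees. A spanning tree omits at most one edge of each chain. So this expression is a polynomial in the $\ell_\nu$ with periodic coefficients.
\end{proof}

\begin{proposition}\label{prop: conductor}
Let $A/K$ be an abelian variety which is semistable over a Galois extension $L/K$ with group $G$. Put $\BB=\NN_L^0$ and $D=D(L/K)$. Then $c(A)$ depends only on the ring $L^\circ/\pi_L^{3D}$ and the group scheme $\BB\otimes L^\circ/\pi_L^{3D}$, with their $G$-actions.
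\end{proposition}

\begin{proof}
We use the notation of \ref{trace}. Put $g=\dim A$ and $\Lambda=\Lie\,\BB$. Then $\Lie\,\NN_K\subset\Lambda^G$, and
$$c(A)=c_1+c_2/e,\qquad c_1=\length_{K^\circ}(\Lambda^G/\Lie\,\NN_K),\quad c_2=\length_{L^\circ}(\Lambda/L^\circ\Lambda^G).$$
Let $i_0$ be least with $ei_0\ge D$. Then $\varpi\pi_K$ divides $\pi_K^{i_0}$, and $v(\varpi\pi_K^{i_0})<3D$.

Expanding in trace-dual bases of $L/K$ shows that $\pi^d\Lambda\subset L^\circ\Lambda^G$. So $c_2$ depends only on the image of $\Lambda^G$ in $\Lambda/\pi_K^{i_0}$. By Lemma \ref{lem: semilinear}(a), this image is determined by the given data.

For $c_1$, let $P_i$ be the image of $\BB(L^\circ)^G$ in $\BB(L^\circ/\pi_K^i)$. For $i\ge i_0$, Lemma \ref{lem: semilinear}(c), applied to formal fibers, shows that $P_i$ is also the image of $\BB(L^\circ/\varpi\pi_K^i)^G$. So $P_i$ is an algebraic subgroup of the Greenberg realisation, and $P_{i_0}$ is determined by the given data. It remains to prove that $\dim P_{i_0}=gi_0-c_1$.

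Let $i\ge i_0$. The kernel of $\BB(L^\circ/\pi_K^{2i})\to\BB(L^\circ/\pi_K^i)$ is equivariantly isomorphic to $\Lambda/\pi_K^i\Lambda$. By parts (a) and (c) of Lemma \ref{lem: semilinear}, the kernel of $P_{i+1}\to P_i$ is therefore $\Lambda^G/\pi_K\Lambda^G$, which has dimension $g$. Hence $\dim P_i-gi$ is constant for $i\ge i_0$, and we may compute it for $i$ large.

The group $\NN_K^0(K^\circ)$ has finite index in $\BB(L^\circ)^G$. So $\dim P_i$ is the dimension of the image of $\NN_K^0(K^\circ/\pi_K^i)$, a group of dimension $gi$, under
$$\iota\colon\NN_K^0\to\mathrm{Res}_{L^\circ/K^\circ}\BB.$$
The map $\iota$ is a closed immersion on the generic fiber. Hence a fixed power of $\pi_K$ kills the ideal of the identity section in $\ker\iota$. For $i$ large, every point of $\ker\iota$ modulo $\pi_K^i$ is then trivial modulo $\pi_K^{\lceil i/2\rceil}$. These points form the kernel of $\Lie\,\iota$ modulo $\pi_K^{\lfloor i/2\rfloor}$, which has dimension $c_1$. Thus $\dim P_i=gi-c_1$.
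\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: abelian}]
Choose a finite Galois extension $L/K$ over which $A$ is semistable. The identity component of a semistable N\'eron model commutes with base change. By additivity of lengths, the left side of the formula equals $c(A)p^n-c(A_{K_n})$.

For $n\gg0$, the group scheme $\NN^0_{L_n}=\NN^0_L\otimes L_n^\circ$ is constant modulo $\pi_{L_n}^{3D}$. Let $B$ be its special fiber. By \ref{norms}, the data of Proposition \ref{prop: conductor} at level $n$ are isomorphic to $\kappa[t]/t^{3D}$ and $B^{(p^n)}\otimes\kappa[t]/t^{3D}$, with the diagonal action. The group $B$ with its $G$-action is defined over a finite field. Hence $\varepsilon(n)=c(A_{K_n})$ is periodic for $n\gg0$.
\end{proof}

\begin{remark}
We used only properties (i)--(iii) of \ref{norms}. They hold for any arithmetically profinite tower with steps of degree $p$, such as $K(\pi_K^{1/p^n})$ in characteristic $0$. They also hold for the tower $K^{1/p^n}$ in characteristic $p$, with $\kappa((t))=L$. So Theorems \ref{thm: tower} and \ref{thm: abelian} apply to these towers too, and in particular to iterated Frobenius pullbacks.
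\end{remark}

\section{Untilting}\label{sec: lift}

\begin{proof}[Proof of Theorem \ref{thm: lift}]
Put $D=D(L^\flat/K^\flat)$. Identify $K^\circ/p$ with $\kappa[s]/s^{v_K(p)}$, and lift the minimal polynomial of $t$ to an Eisenstein polynomial over $K^\circ$. It defines an extension $L/K$ with $L^\circ/\pi_L^{22D}\cong\kappa[t]/t^{22D}$. As in Lemma \ref{lem: tilt}, Hensel's lemma shows that $L/K$ is Galois with group $G$ and that $L^\flat/K^\flat$ is a tilt of it.

The universal deformation ring of $Y$ is $R=W(\kappa)[[z_1,\dots,z_r]]$, and the coordinates can be chosen so that each node is smoothed by one of them \cite[\S1]{DM}. The group $G$ acts on $R$ and on the universal curve. Hence it acts on $\mathrm{Hom}(R,L^\circ)=\mm_L^r$ as in Lemma \ref{lem: semilinear}(c).

The origin is fixed modulo $p$, and $v_L(p)\ge22D$. So there is a fixed point $z\equiv0\bmod\pi_L^{21D}$. The tangent space at $z$ is a semilinear representation of $G$, so it is spanned by invariant vectors. Choose an integral invariant vector $\zeta$ with no zero coordinate. The point $z+\pi_K^i\zeta$ is fixed modulo $\pi_K^{2i}$. For $i$ large, Lemma \ref{lem: semilinear}(c) corrects it to a fixed point which has no zero coordinate and is still divisible by $\pi_L^{21D}$.

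This point gives a stable curve $\YY/L^\circ$ with smooth generic fiber and a semilinear $G$-action, and $\YY$ is constant modulo $\pi_L^{21D}$. Its generic fiber descends to a curve $C/K$. Proposition \ref{prop: main} applies to $C$ and completes the proof.
\end{proof}

\end{document}
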